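\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title[Crepant Resolution Conjecture on the Picard Stack]
{Crepant Resolution Conjecture on the Picard Stack for ADE Singularities}
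\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite subgroup $G\subset SU(2)$ we prove the Crepant Resolution Conjecture for $[\bC^2/G]$ in all genera as an identity of algebraic cycles, with the surface twisted along the curve by an arbitrary torus bundle. The identity holds in the Chow ring of the base of any family of prestable curves. Both sides are given by one explicit sum over graphs.
\end{abstract}
\maketitle

\section{Introduction}

Let $G\subset SU(2)$ be a nontrivial finite group, let $\cX=[\bC^2/G]$, and let $Y$ be the minimal resolution of $\bC^2/G$. The Crepant Resolution Conjecture of Ruan \cite{Rua} and Bryan-Graber \cite{BG} predicts that the equivariant Gromov-Witten theories of $\cX$ and $Y$ agree after analytic continuation. In genus zero it was proved by Coates-Corti-Iritani-Tseng \cite{CCIT1} in type $A$ and by Hu \cite{Hu} in type $D$. For the version concerning cohomology rings see Li-Perroni \cite{LP}. Zhou \cite{Zho} computed the stationary invariants of $[\bC^2/\bZ_n]$ in all genera and matched them with those found by Maulik \cite{Mau} for $Y$. All descendants were treated by Brini-Cavalieri-Ross \cite{BCR} in type $A$ and by Brini-Ma \cite{BM} in type $D$.

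These theorems compare intersection numbers for maps to a fixed surface. Here we let the surface vary along the curve, and we compare the virtual cycles themselves up to rational equivalence.

Let $\widetilde T=(\bC^*)^2$ if $G=\bZ_n$, and $\widetilde T=G\cdot\bC^*\subset GL_2(\bC)$ otherwise. The torus $T=\widetilde T/G$ acts on $\cX$ and on $Y$. Denote its equivariant parameter by $\lambda$ and the weights of $\bC^2$ by $\lambda_1,\lambda_2$. Let $H_\cX$ and $H_Y$ be the equivariant (orbifold) cohomology groups.

Consider a family $C\to S$ of prestable curves of genus $g$ with $m$ markings, over a scheme of finite type, and a $T$-torsor $\cP$ on $C$. This is the same as a map from $S$ to the universal Picard stack of $T$. The torsor defines bundles over $C$ with fibers $\cX$ and $Y$. We push the virtual classes of their spaces of sections forward to $S$, and obtain generating series
$$Z^\cX_\tau(\alpha_1,\dots,\alpha_m),\qquad Z^Y_\sigma(\alpha_1,\dots,\alpha_m)$$
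with coefficients in the operational Chow ring $CH^*(S)\otimes\bC(\lambda)$. See \S\ref{sec:Def}. Our main result is:

\begin{Theorem}\label{thm:Main}
There are a graded $\bC[\lambda]$-linear isometry $L:H_\cX\to H_Y$ with $L(1)=1$, a point $\sigma_0\in H^2_Y$, and a path from the large radius limit to $\sigma_0$, depending only on $G$, with the following property. For all $g,m\geq0$, all $(C\to S,\cP)$ and all $\alpha_l\in H_\cX$,
\begin{equation}\label{eqn:Main}
Z^\cX_\tau(\alpha_1,\dots,\alpha_m)=Z^Y_{\sigma_0+L\tau}(L\alpha_1,\dots,L\alpha_m),\qquad \tau\in H^2_\cX,
\end{equation}
after analytic continuation. In each codimension the two sides are finite combinations of Chow classes, and it is their coefficients that are continued. For $G=\bZ_n$ with generator $h=\mathrm{diag}(e^{2\pi i/n},e^{-2\pi i/n})$ and $\tau=\sum_a x_a\one_{h^a}$, the change of variables is that of Bryan-Graber:
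\begin{equation}\label{eqn:BG}
e^{\sigma\cdot E_j}=\exp\biggl(\frac{2\pi i}{n}+\frac{2i}{n}\sum_{a=1}^{n-1}\sin\frac{a\pi}{n}\cdot e^{2\pi i aj/n}x_a\biggr).
\end{equation}
\end{Theorem}

No terms of low degree are discarded, and $(g,m)$ may be unstable. We mention three special cases.

(1) Let $S=\Mbar_{g,m}$ and let $\cP$ be trivial. Then the two cohomological field theories agree in $CH^*(\Mbar_{g,m})$, to all orders in $\lambda$. The correlators of \cite{Zho} are the integrals of the left side against $\psi$-monomials of degree $g$, for $G=\bZ_n$, $\tau=0$ and $\lambda_1=\lambda_2$.

(2) Let $B$ be a smooth projective variety with a $T$-torsor, and let $S=\Mbar_{g,m}(B,\beta)$. Cap (\ref{eqn:Main}) with the virtual class of $S$. Then the virtual cycles of the associated $\cX$-bundle and $Y$-bundle over $B$ agree in $CH_*(S)$. Any other cycle on $S$, such as a reduced virtual class, may be used instead.

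(3) Let $\cP$ be induced from $\omega_{\log}$ by a cocharacter of $T$. This gives the conjecture for every $R$-charge. In type $A$ the left side is then built from Chiodo's classes \cite{Chi} for roots of powers of $\omega_{\log}$.

We prove Theorem \ref{thm:Main} by computing both sides. In type $A$, let $N=\bZ^2+\bZ(\frac1n,-\frac1n)$ be the cocharacter lattice of $T$ and put $v_a=(1-\frac an,\frac an)$. On $\Spec\bC[N]$ define
\begin{equation}\label{eqn:WA}
W=\sum_{a=0}^nc_aX^{v_a}-\lambda_1\log X_1-\lambda_2\log X_2,\qquad c_0=c_n=1,
\end{equation}
and let $\omega$ be the invariant volume form given by a basis of $N$. In types $D$ and $E$, let $a_1,a_2,a_3$ be the orders of the orbifold points of $[\bP^1/\Gbar]$, where $\Gbar=G/\pm1$, and put $t=\lambda_1+\lambda_2$. On $\bC^3\times\bC^*$ define
\begin{equation}\label{eqn:WE}
W=w\Bigl(c_0+\sum_{i=1}^3\sum_{j=1}^{a_i}c_{ij}x_i^j-x_1x_2x_3\Bigr)-t\log w,\qquad c_{ia_i}=1,
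\end{equation}
and let $\omega=\sqrt{-1}\,dx_1dx_2dx_3dw$.

In both cases the free coefficients are indexed by the exceptional curves $E\subset Y$. We write them as $c_E$, write $X^E$ for their monomials, and put $q_E=\prod_{E'}c_{E'}^{E\cdot E'}$. For a nondegenerate critical point $p$ of $W$ let
$$\cG_p(\phi)=\phi(p)\Hess(p)^{-1/2}+O(z)$$
be the normalized stationary phase expansion of $\int\phi\,e^{(W-W(p))/z}\omega$ at $p$. The Hessian determinant is taken with respect to $\omega$.

\begin{Theorem}\label{thm:Formula}
There are mirror maps $\tau(c)\in H^2_\cX$, defined near a point $c^0$ with $\tau(c^0)=0$, and $\sigma(c)\in H^2_Y$, defined near $q=0$. The classes $1,\pd\tau/\pd c_E$ form a basis of $H_\cX$, and $1,\pd\sigma/\pd c_E$ form a basis of $H_Y$. Identify both bases with $1,X^E$. Then $Z^\cX_{\tau(c)}$ and $Z^Y_{\sigma(c)}$ both equal the graph sum (\ref{eqn:Graph}) whose colors are the critical points $p$ of $W$, with
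$$u_p=W(p),\qquad \ell_p(\phi)=\cG_p(\phi)|_{z=-\psi},$$
and with $v_p,e_{pp'}$ given by (\ref{eqn:VE}) for the pairing $\sum_p\phi(p)\phi'(p)/\Hess(p)$.
\end{Theorem}

For example, let $G=\bZ_2$, $\lambda_1=\lambda_2=t/2$ and $m=0$. Let $C$ be a single smooth curve, with a torsor of degree $d$ under the scalar subtorus $\bC^*/\pm1$. Then both sides equal
$$2^{g-1}t^{2g-2-d}\bigl[(c+2)^{d+1-g}+(-1)^{g-1}(c-2)^{d+1-g}\bigr],$$
where $c=2\sin(x/2)$ for $\tau=x\one_{-1}$, and $c=2\cosh y$ for $\sigma=y[E]$.

Teleman's classification \cite{Tel} applies neither to Chow classes nor to twisted targets, so we derive the graph sums directly. We follow Givental's localization method \cite{Giv}, which Coates-Givental-Tseng \cite{CGT} extended to the numerical invariants of toric bundles. The idea of working on the Picard stack comes from the theory of double ramification cycles \cite{JPPZ,BHPSS}. Constants are fixed by Stirling's formula, as in \cite{BCR,BM}. In types $D$ and $E$ we use the mirror of $[\bP^1/\Gbar]$ from \cite{Ros,IST}; compare the duality of Brini-Ma-Strachan \cite{BMS}.

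Two things are not done here. Our classes are defined by localization, so we treat bundles of singularities and not arbitrary compact orbifolds with transversal singularities. Also, in types $D$ and $E$ we obtain $(\sigma_0,L)$ from the mirror maps, and do not put it in closed form.

\section{Equivariant Gromov-Witten Classes on the Picard Stack}

In this section we define $Z^\cX$ and $Z^Y$ and reduce them to sums over graphs.

\subsection{Definition of the classes}\label{sec:Def}

Consider maps $C'\to C$ of prestable curves of genus $g$ which collapse some rational trees and are isomorphisms elsewhere. The curve $C'$ has $m+k$ markings, and the first $m$ lie over those of $C$. The stack of such contractions is smooth. It is flat over the stack of curves $C$, since locally it is a stabilization morphism \cite{Beh}.

For $\mathcal Z=\cX$ or $Y$ put $\mathcal Z_\cP=C\times_{BT}[\mathcal Z/T]$. Let $p:\fS_k\to S$ be the stack of (twisted \cite{AGV}) stable maps $f:C'\to\mathcal Z_\cP$ which lie over a contraction. It has the perfect obstruction theory $R\pi_*f^*T_{\mathcal Z_\cP/C}$ relative to the stack of contractions. Thus every cycle on $S$ has a virtual pullback to $\fS_k$. The torus acts along the fibers, and in each curve class the fixed locus is proper over $S$. So $p_*$ is defined by virtual localization \cite{GP}. Put
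\begin{align*}
Z^\cX_\tau(\alpha_1,\dots,\alpha_m)&=\sum_{k\geq0}\frac1{k!}\,p_*\Bigl(\prod_{l=1}^m\ev_l^*\alpha_l\prod_{j=1}^k\ev_{m+j}^*\tau\cap[\fS_k]^{vir}\Bigr),\\
Z^Y_\sigma(\alpha_1,\dots,\alpha_m)&=\sum_{\beta\in H_2^T(Y)}e^{\sigma\cdot\beta}\,p_*\Bigl(\prod_{l=1}^m\ev_l^*\alpha_l\cap[\fS_{0,\beta}]^{vir}\Bigr).
\end{align*}
These classes commute with base change, so $S$ may also be a Deligne-Mumford stack. For trivial $\cP$ and $S=\Mbar_{g,m}$ they are the usual cohomological field theories with unit. We denote their quantum products by $*$.

Under evaluation $\lambda$ pulls back to
$$\xi=\lambda+c_1(\cP).$$
For a function $f$ of $\lambda$ we define $f(\xi)$ by Taylor expansion. For a cocharacter $d$ of $T$, we write $\pd_d$ for the derivative in $\lambda$ along $d$.

\subsection{Graph sums}

Let $\bK$ be the algebraic closure of $\bC(\lambda)$. Let $\Lambda$ be a ring of formal series over $\bK$, complete with respect to an ideal whose elements we call small. Write $K=c_1(\omega_{\log})$ and
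$$V_C(u,v)=\exp\pi_*\bigl(u(\xi)-K\log v(\xi,K)\bigr),\qquad v\in\Lambda[[\psi]]^\times.$$
If $\cP$ has degree $d$, the codimension zero part of this class is $e^{\pd_du}v(0)^{2-2g-m}$. The function $u$ may contain logarithms. It enters only through the $e^{\pd_du}$, and these will be units of $\Lambda$ times monomials independent of $\lambda$.

Suppose given a finite set of colors $i$, with functions $u_i,v_i$ as above, $\bC[\lambda]$-linear maps $\ell_i:H\to\Lambda[[\psi]]$, and series $e_{ij}(\psi,\psi')=e_{ji}(\psi',\psi)$. We require the constant terms of the $\ell_i$ to form a basis of the dual of $H\otimes\Lambda$. The {\em graph sum} of these data is
\begin{equation}\label{eqn:Graph}
\sum_\Gamma\frac1{|\Aut\Gamma|}\,\iota_{\Gamma*}\biggl(\prod_{\text{vertices}}V(u_i,v_i)\prod_{\text{legs}}\ell_i(\alpha_l)(\psi_l)\prod_{\text{edges}}e_{ij}(\psi,\psi')\biggr).
\end{equation}
Here $\Gamma$ runs over the dual graphs with colored vertices, stable or not, and $\iota_\Gamma$ is the gluing map pulled back to $S$. At a leg or an edge, $\lambda$ is replaced by the value of $\xi$ at that point. We use this convention throughout. Only finitely many graphs contribute over a given $S$. We also write
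$$r_i(\alpha)=\ell_i(\alpha)|_{\psi=-z}.$$

\subsection{Integrating out extra markings}

Let $p_k:C[k]\to S$ be the $k$-fold iterated universal curve. It parametrizes the contractions $C'\to C$ with $k$ extra markings whose collapsed components are stable. Let $[\,\cdot\,]_+$ denote the part with nonnegative powers of $\psi$.

\begin{lemma}\label{lm:Push}
Let $f_l,b\in\Lambda[[\psi]]$ with $b$ small. Define $\tilde v$ and a small $\delta\in\Lambda$ by $[e^{\delta/\psi}(\psi v-b)]_+=\psi\tilde v$. Then
$$\sum_k\frac1{k!}\,p_{k*}\Bigl(V_{C'}(u,v)\prod_{l=1}^mf_l(\psi_l)\prod_{j=1}^kb(\psi_{m+j})\Bigr)=V_C(u+\delta,\tilde v)\prod_{l=1}^m[e^{\delta/\psi_l}f_l]_+.$$
\end{lemma}

\begin{proof}
On $C[1]=C$ we have $\psi_{m+1}=K$ and $\psi_l=p_1^*\psi_l+D_l$, where $D_l$ is the $l$-th section and $KD_l=0$. For any series $h$ we also have the usual comparison of $\kappa$-classes
\begin{equation}\label{eqn:Kappa}
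\pi'_*\bigl(K'h(\xi,K')\bigr)=p_1^*\pi_*\bigl(Kh(\xi,K)\bigr)+h(\psi_{m+1}),
\end{equation}
and $\pi'_*u(\xi)=p_1^*\pi_*u(\xi)$. So we may assume $u=0$.

First let $v=1$. Suppose that $b=\delta$ is independent of $\psi$. Forgetting one point either multiplies by $\pi_*\delta(\xi)$ or replaces one $f_l$ by $[\delta f_l/\psi_l]_+$. These operations commute, and their exponential is the stated formula.

Suppose instead that $b=\psi h$. Then the $\psi_l$ may be replaced by their pullbacks. By (\ref{eqn:Kappa}),
$$\frac{d}{d\epsilon}V_C(0,1-\epsilon h)=p_{1*}\bigl(b(\psi_{m+1})V_{C'}(0,1-\epsilon h)\bigr).$$
Taylor's formula in $\epsilon$ shows that the sum is $V_C(0,1-h)\prod f_l$.

For general $b$ write $b=\delta+(b-\delta)$, and forget first the points carrying $\delta$. The other points then carry $[e^{\delta/\psi}(b-\delta)]_+=\psi(1-\tilde v)$, and the second case applies. All of this needs $b$ to be small only modulo $\psi^2$.

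Finally, write $v=v(0)(1-h)$. By (\ref{eqn:Kappa}), the factor $v(0)$ divides each $b$ by $v(0)$. By the second case, the factor $1-h$ amounts to further points carrying $\psi h$. So we apply the case $v=1$ to $b/v(0)+\psi h$.
\end{proof}

Let $Z$ be a system of classes as above. Choose an operator $A(\psi)$ on $H\otimes\Lambda$ with $A-1$ small, a small symmetric bivector $B(\psi,\psi')$, and a small vector $b(\psi)$. The {\em graft} of $Z$ is the sum over dual graphs with $A$ on the legs, $B$ on the edges, and
$$\sum_k\frac1{k!}\,p_{k*}Z\bigl(\dots,b(\psi),\dots,b(\psi)\bigr)$$
at the vertices. The $\psi$-classes are taken before pushing forward.

\begin{lemma}\label{lm:Graft}
A graft of a graph sum is a graph sum. Its data are congruent to the original data modulo small elements.
\end{lemma}

\begin{proof}
Substitute (\ref{eqn:Graph}) for $Z$ on the curves $C'$. The vertices which are entirely collapsed in $C$ form trees of stable rational curves. Each tree lies over a marking, a node, or another point of $C$. The corresponding stratum is a product of spaces $\Mbar_{0,k}$, one for each collapsed vertex, and of iterated universal curves, one for each remaining vertex.

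On a tree, $\xi$ is pulled back from the image point. So integrating over the spaces $\Mbar_{0,k}$ turns the three kinds of trees into a leg term, an edge term, and an insertion $b_i(\psi)$ at an extra point. These depend only on the adjacent colors, the adjacent $\psi$-classes and $\xi$. By stability, a tree has at least as many insertions $b$ as vertices, so the sums over trees converge and are small. Now apply Lemma \ref{lm:Push} at each remaining vertex.
\end{proof}

\subsection{Computations for the orbifold and for the resolution}

Define
$$\gamma_\theta(\lambda)=\lambda^\theta\exp\Bigl(-\sum_{k\geq1}\frac{B_{k+1}(\theta)}{k(k+1)}\frac{z^k}{\lambda^k}\Bigr),\qquad\text{so that}\quad\gamma_{\theta+1}=(\lambda-\theta z)\gamma_\theta.$$
By Stirling's formula, $\lambda^{-1/2}\gamma_\theta$ is the normalized stationary phase expansion of $\int X^\theta e^{(X-\lambda\log X)/z}dX/X$.

For $h\in G$ and $\rho\in\Irr(G)$, let $\rho[h]$ be the scalar by which the sum of the conjugates of $h$ acts on $\rho$. A cocharacter $d$ of $T$ has rational weights $d_1,d_2$ on $\bC^2$, and $e^{2\pi id}$ is a central element of $G$.

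\begin{proposition}\label{prop:X}
$Z^\cX_\tau$ is a graph sum over $\bK[[\tau]]$ with colors $\rho\in\Irr(G)$. Let $h$ have eigenvalues $e^{2\pi i\theta_1},e^{2\pi i\theta_2}$ with $0\leq\theta_a<1$. Then at $\tau=0$,
\begin{equation}\label{eqn:Orb}
r_\rho(\one_h)=\frac{\dim\rho\cdot\rho[h]}{|G|\sqrt{\lambda_1\lambda_2}}\,\gamma_{\theta_1}(\lambda_1)\gamma_{\theta_2}(\lambda_2),\qquad
e^{-\pd_du_\rho}=\rho[e^{2\pi id}]\,\lambda_1^{d_1}\lambda_2^{d_2}.
\end{equation}
The same holds for trivial $G$ and any torus acting on $\bC^2$ with nonzero weights.
\end{proposition}

\begin{proof}
$Z^\cX_\tau$ is the graft of $Z^\cX_0$ with $A=1$, $B=0$, $b=\tau$. So let $\tau=0$. The fixed locus is then the stack of lifts of $\cP$ to a $\widetilde T$-torsor on a twisted curve over $C$. We must push forward $1/e(R\pi_*\mathcal V)$, where $\mathcal V$ is the associated rank two bundle.

With rational coefficients, the Chern roots of $\mathcal V$ and of its eigenbundles at the orbifold points are $\xi_a-\lambda_a$. For each root, the Grothendieck-Riemann-Roch formula \cite{Chi,Tse} has a term $\pi_*(e^{\xi_a-\lambda_a}K/(e^K-1))$. It also has terms at the markings and nodes, which are those for trivial $\cP$ multiplied by $e^{\xi_a-\lambda_a}$. The logarithm of the inverse Euler class is $-\sum_k\pd_{\lambda_a}^k(\log\lambda_a)\ch_k$, summed over $a$. Hence the factor $e^{\xi_a-\lambda_a}$ replaces $\lambda$ by $\xi$ in every term, and it produces one new term $\pi_*\sum_a(\xi_a-\xi_a\log\xi_a)$. Exponentiating gives a sum over graphs, as in \cite{JPPZ}, with the factor $\gamma_{\theta_1}\gamma_{\theta_2}$ at $z=-\psi$ on each leg.

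At a vertex of genus $g$ and degree $d$ with monodromies $h_l$, the stack of lifts has degree
$$\sum_\rho\Bigl(\frac{\dim\rho}{|G|}\Bigr)^{2-2g}\rho[e^{-2\pi id}]\prod_l\rho[h_l]$$
by the Frobenius formula (compare \cite{JK}). So the pushforward is the known graph sum for trivial $\cP$ \cite{Tse,LZ}, with $\lambda$ replaced by $\xi$ and with the stated $u_\rho$.
\end{proof}

\begin{proposition}\label{prop:Y}
$Z^Y_\sigma$ is a graft of the theory of the total space of the normal bundle of $Y^T$. The small elements are generated by the $e^{\sigma\cdot E}$ with $E\not\subset Y^T$. In particular $Z^Y_\sigma$ is a graph sum in type $A$.
\end{proposition}

\begin{proof}
For a $T$-fixed section, each component of $C'$ which is not collapsed in $C$ maps to $Y^T$. Call a connected component of the preimage of $Y^T$ principal if it contains such a component. The principal components are stable sections of $Y^T$ over the pieces of a partial normalization of $C$.

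The rest of $C'$ consists of rational trees in fibers of $Y_\cP$. Each tree meets the principal components in one or two nodes, where its branch covers the closure of a one-dimensional orbit. So the smoothing parameter of such a node has nonzero weight, and the localization formula factors there.

The principal components contribute the theory of the normal bundle. The trees contribute fixed point terms of genus zero integrals on $Y$ with one or two markings, with $\lambda$ replaced by $\xi$, divided by the smoothing factors. Trees over a marking give $A-1$, trees over a node give $B$, and the others give $b$. Every tree has positive degree on some $E\not\subset Y^T$, so these terms are small.

In type $A$ the fixed points are isolated, and Proposition \ref{prop:X} and Lemma \ref{lm:Graft} apply. The weight $e^{\sigma\cdot\beta}$ adds the restriction of $\sigma$ to $u_i$.
\end{proof}

\subsection{Identification of the data}

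The next argument is borrowed from \cite{Tel}. Let $\phi_a,\phi^a$ be dual bases of $H$, and put $\chi_i(\alpha)=\ell_i(\alpha)(0)/v_i(0)$.

\begin{lemma}\label{lm:Data}
Suppose that $Z^\cX_\tau$ or $Z^Y_\sigma$ is a graph sum. Its data are unique up to permuting the colors and changing one sign for each color. The $\chi_i$ are the characters of the quantum product, and
\begin{equation}\label{eqn:VE}
v_i=\ell_i(1),\qquad e_{ij}=\frac{\delta_{ij}-\sum_a\ell_i(\phi_a)(\psi)\,\ell_j(\phi^a)(\psi')}{\psi+\psi'}.
\end{equation}
If $\pd_\eta$ is the derivative in $\tau$ or $\sigma$ along a class $\eta$, then
\begin{equation}\label{eqn:QDE}
(z\pd_\eta+\chi_i(\eta))\,r_i(\alpha)=r_i(\eta*\alpha),\qquad\pd_\eta\pd_du_i=\pd_d\chi_i(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Take $\cP$ trivial. On $\cM_{g,m}$ the graph sum is $\sum_iV(0,v_i)\prod_l\ell_i(\alpha_l)(\psi_l)$. Its degree zero part $\sum_iv_i(0)^{2-2g}\prod_l\chi_i(\alpha_l)$ determines the $\chi_i$ and $v_i(0)^2$.

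In any fixed degree and for large $g$, the $\kappa$- and $\psi$-classes satisfy no relation in $H^*(\cM_{g,m})$ \cite{Loo}. So we may set $\psi_1=0$ and choose $\alpha_1$ to kill all colors but one. This determines $v_i$ and $\ell_i$. The unit axiom and (\ref{eqn:Kappa}) give $v_i=\ell_i(1)$.

Next pull back to $\cM_{g_1,2}\times\cM_{g_2,2}$ and isolate one color on each factor. The graph sum puts $\delta_{ij}-(\psi+\psi')e_{ij}$ at the node, so the splitting axiom gives the formula for $e_{ij}$. At $\psi=\psi'=0$ we see that the constant terms of the $\ell_i$ are orthonormal. Hence the $\chi_i$ are the characters. A smooth curve with a torsor of degree $d$ then determines $e^{\pd_du_i}$.

Let $\epsilon^2=0$. Shifting the parameter by $\epsilon\eta$ is the graft with $b=\epsilon\eta$; for $Y$ this is the divisor equation. By the proof of Lemma \ref{lm:Graft}, it adds $\epsilon\chi_i(\eta)$ to $u_i$. It adds to $\ell_i(\alpha)$ the product of $\epsilon$ with
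$$\Bigl[\frac{\chi_i(\eta)\ell_i(\alpha)}{\psi}\Bigr]_++\sum_je_{ij}(\psi,0)\chi_j(\eta)\ell_j(\alpha)(0)=\frac{\chi_i(\eta)\ell_i(\alpha)-\ell_i(\eta*\alpha)}{\psi}.$$
The uniqueness argument works over $\Lambda[\epsilon]$, and (\ref{eqn:QDE}) follows.
\end{proof}

\section{Crepant Resolution Conjecture for Type A Singularities}

In this section we identify the data with stationary phase expansions. Everything except the two propositions and formula (\ref{eqn:BG}) applies to all types. In types $D$ and $E$ we write $X^d=w^d$, so that $e^{-\pd_dW(p)}=X^d(p)$ in all cases.

For generic $c$, the function $W$ has at most $|\Irr(G)|$ critical points. In type $A$ they are the roots of an equation of degree $n$. In types $D$ and $E$ they correspond to critical points of the polynomial in parentheses in (\ref{eqn:WE}), whose Jacobian ring has dimension $a_1+a_2+a_3-1$ \cite{IST}.

We denote by $\sS$ Givental's fundamental solution. It satisfies $z\pd_\eta\sS(\alpha)=\sS(\eta*\alpha)$, and $\sS_\tau(1)=1+\tau/z+O(z^{-2})$ is the $J$-function.

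\subsection{The orbifold point}

Give each $X^E$ the degree of $z$, and write $r^0_\rho$ for $r_\rho$ at $\tau=0$.

\begin{lemma}\label{lm:Orb}
Suppose that at $c=c^0$ there are distinct nondegenerate critical points $p_\rho$ with $X^d(p_\rho)=e^{-\pd_du_\rho}|_{\tau=0}$. Suppose that for every monomial $\phi$ in the $X^E$ there is $\Theta(\phi)\in H_\cX[z]$, homogeneous of the same degree, such that:
\begin{enumerate}
\item $\cG_{p_\rho}(\phi)=r^0_\rho(\Theta(\phi))$ for all $\rho$;
\item $\Theta(1)=1$, and for $\phi\neq1$ the coefficient of $1$ in $\Theta(\phi)$ vanishes at $\lambda=0$;
\item $1$ and the $\Theta(X^E)$ form a basis.
\end{enumerate}
Then Theorem \ref{thm:Formula} holds for $\cX$.
\end{lemma}

\begin{proof}
Let $U_\rho$ be the canonical coordinates on $H_\cX\otimes\bK$, with $dU_\rho=\chi_\rho$ and $U_\rho(0)=0$. By (\ref{eqn:QDE}), $e^{U_\rho/z}r_\rho=r_\rho^0\circ\sS_\tau$. Define formal series $\tau(c)$ and $a(c)\in H_\cX\otimes\bK[[z]]$ by
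$$U_\rho(\tau(c))=W(p_\rho(c))-W(p_\rho(c^0)),\qquad r_\rho(a)=\cG_{p_\rho(c)}(1).$$
Expand the integrals in $c-c^0$. By (1), (2) and homogeneity,
$$\sS_{\tau(c)}(a)=\Theta\Bigl(\exp\sum_E(c_E-c_E^0)X^E/z\Bigr)=1+\tau'(c)/z+O(z^{-2}),$$
where $\tau'$ has coefficients in $H^2_\cX$. So each Taylor coefficient of $a-1$ involves only negative powers of $z$. It is also a power series in $z$. Hence $a=1$ and $\tau=\tau'$, and (3) gives the required basis.

Differentiating $r_\rho(1)=\cG_{p_\rho}(1)$ gives $r_\rho(\pd\tau/\pd c_E)=\cG_{p_\rho}(X^E)$. In particular $\chi_\rho(\pd\tau/\pd c_E)=\pd W(p_\rho)/\pd c_E$. By (\ref{eqn:QDE}), the ratio $e^{-\pd_du_\rho}/X^d(p_\rho)$ is independent of $c$, so it is $1$.
\end{proof}

\begin{proposition}
Theorem \ref{thm:Formula} holds for $[\bC^2/\bZ_n]$.
\end{proposition}

\begin{proof}
Take $c_E^0=0$. The critical points are the $n$ points over $(X_1,X_2)=(\lambda_1,\lambda_2)$. The variables separate, and for $a=(a_1,a_2)\in N$,
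$$\cG_{p_\rho}(X^a)=\frac{\rho(e^{2\pi ia})}{n\sqrt{\lambda_1\lambda_2}}\,\gamma_{a_1}(\lambda_1)\gamma_{a_2}(\lambda_2).$$
A nonconstant monomial in the $X^E$ has $a_1,a_2>0$. Now (\ref{eqn:Orb}) and the recursion for $\gamma_\theta$ give the hypotheses of Lemma \ref{lm:Orb}.
\end{proof}

\subsection{A characterization of stationary phase expansions}

Let $\bF\supset\bK$ be an algebraically closed field with commuting derivations $\pd_v=\pd/\pd c_v$, for $v$ in a set of exponents of $W$. Assume that this set contains a lattice basis $v_1,\dots,v_k$. Let $\mathcal R$ be the $\bF$-algebra generated by the monomials of $W$.

\begin{lemma}\label{lm:Phase}
Let $\ell:\mathcal R[z]\to\bF[[z]]$ be $\bF[z]$-linear with $\ell(1)|_{z=0}\neq0$. Suppose that:
\begin{enumerate}
\item $\ell(X^v\phi)=(z\pd_v+\mu_v)\ell(\phi)$ for monomials $\phi$, where $\mu_v\in\bF$ and $\mu_{v_1},\dots,\mu_{v_k}\neq0$;
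\item $\ell(\phi)=0$ whenever $\phi e^{W/z}\omega$ is the Lie derivative of $z\phi'e^{W/z}\omega$ along an invariant vector field, for some $\phi'\in\mathcal R$.
\end{enumerate}
Then the point $p$ with $X^{v_j}(p)=\mu_{v_j}$ is a nondegenerate critical point, and $\ell=C\cG_p$ for a series $C(z)$ killed by all $\pd_v$.
\end{lemma}

\begin{proof}
Use the coordinates $y_j=X^{v_j}$. Any monomial becomes a polynomial in the $y_j$ after multiplication by a monomial in them. So (1) gives $\ell(\phi)\equiv\phi(p)\ell(1)$ modulo $z$, and then $p$ is critical by (2). We have $\pd W/\pd y_j=c_{v_j}+\cdots$, where the other terms do not involve $c_{v_1},\dots,c_{v_k}$. Applying the $\pd_{v_l}$ to these equations at $p$ shows that the Hessian is invertible.

Let $\mathfrak n=(y_j-\mu_{v_j})$ be the ideal of $p$, and let $\pd_v$ act on $\mathcal R$ through the coefficients. By (1),
$$\ell((y_j-\mu_{v_j})\phi)=z\pd_{v_j}\ell(\phi)-z\ell(\pd_{v_j}\phi).$$
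By induction $\ell(\mathfrak n^{2s})\subset z^s\bF[[z]]$, so $\ell$ extends to the completion at $p$. There the partial derivatives of $W$ generate $\mathfrak n$, and (2) determines $\ell$ from $\ell(1)$. Since $\cG_p$ satisfies (1) and (2) as well, $\ell=C\cG_p$ with $\pd_vC=0$.
\end{proof}

\subsection{The large radius limit}

\begin{proposition}\label{prop:YA}
Theorem \ref{thm:Formula} holds for $Y$ of type $A$. The formula remains valid for a subtorus which fixes an exceptional curve pointwise.
\end{proposition}

\begin{proof}
Let $c_0$ and $c_n$ vary too. Let $D_v$ be the equivariant classes of the toric divisors. For $X^a\in\mathcal R$ put
\begin{equation}\label{eqn:I}
I(X^a)=\sum_{k}\prod_vc_v^{k_v+D_v/z}\,\frac{\prod_{l\leq0}(D_v+lz)}{\prod_{l\leq k_v}(D_v+lz)},
\end{equation}
where $k$ runs over the integer vectors with $a+\sum k_vv=0$. The toric mirror theorem \cite{CCIT2} says that $I(1)=\sS_{\sigma(c)}(1)$. Here $\sigma(c)=\sum D_v\log c_v+O(q)$ is the coefficient of $1/z$ in $I(1)$, and it converges for small $q$.

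We have $z\pd_vI(\phi)=I(X^v\phi)$, so $I(\phi)=\sS_\sigma(\Theta(\phi))$ with $\Theta(\phi)$ polynomial in $z$. The linear relations among the $D_v$ show, term by term, that $I$ satisfies (2) of Lemma \ref{lm:Phase}. By (\ref{eqn:QDE}), $r_i\circ\Theta$ satisfies (1) with $\mu_v=\chi_i(\pd_v\sigma)$.

Let $v,v'$ be the rays of the fixed point $i$. At $q=0$, the values $c_v\mu_v$ and $c_{v'}\mu_{v'}$ are the tangent weights $w,w'$ at $i$, so they are nonzero. Hence $r_i\circ\Theta=C\cG_p$, with $C$ independent of $c$. By (\ref{eqn:QDE}), $e^{-\pd_du_i}/X^d(p)$ is also independent of $c$. In the coordinates $y=c_vX^v$, $y'=c_{v'}X^{v'}$ we have
$$W=y+y'-w\log(y/c_v)-w'\log(y'/c_{v'})+O(q).$$
Comparing with (\ref{eqn:Orb}) for the trivial group at $q=0$, we get $C=\pm1$ and $e^{-\pd_du_i}=X^d(p)$. Different colors give different points, because $X^v(p)=\chi_i(\pd_v\sigma)$. So every critical point occurs once.

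For the subtorus, suitable coordinates give $W=wf(y)-t\log w$. Here $f$ is a general Laurent polynomial with poles at both $0$ and $\infty$, of total order $n$. There are still $n$ nondegenerate critical points, so the graph sum specializes. The class $Z^Y$ specializes because the fixed loci of the subtorus are proper.
\end{proof}

\subsection{Change of variables}

\begin{proof}[Proof that Theorem \ref{thm:Formula} implies Theorem \ref{thm:Main}]
In each codimension the graph sum is a finite combination of tautological classes. The coefficients are algebraic in $(c,\lambda)$. They are symmetric in the critical points and independent of the signs of the square roots. So they are rational functions.

Let $M(c)$ be the matrix of the basis $1,\pd\tau/\pd c_E$ in a fixed homogeneous basis. For $\phi$ in the basis $1,X^E$, equation (\ref{eqn:QDE}) reads
$$(z\pd_{c_E}+X^E(p))\,\cG_p(\phi)=\cG_p\bigl(X^E*\phi+zM^{-1}(\pd_{c_E}M)\phi\bigr).$$
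The matrix $(\cG_p(\phi))$ is invertible. Hence $M^{-1}dM$ is a rational form determined by $W$. It is regular at $c^0$, and its entries are polynomial in $\lambda$. So $M$ and $\tau$ converge, and they continue along any path avoiding the poles of this form.

The corresponding matrix $M'$ for $Y$ satisfies the same equation, so $L=M'M^{-1}$ is constant. It is graded and preserves the unit and the pairing. Since $d\sigma=L\,d\tau$, we have $\sigma=\sigma_0+L\tau$. This proves (\ref{eqn:Main}) at $\tau=\tau(c)$. Adding a linear form in $\lambda$ to $\tau$ multiplies both sides by the exponential of its value on $\deg\cP$. The resulting classes $\tau$ fill a neighborhood of $0$ in $H^2_\cX$.

In type $A$ one has $e^{\sigma\cdot E_j}=y_j/y_{j+1}$, where $y_1,\dots,y_n$ are the roots of $\sum c_ay^a$ \cite[Appendix A]{CCIT1}. Choose the path so that $y_j=e^{-\pi i(2j-1)/n}$ at $c^0$. At that point $d\log y_j=\frac1n\sum_ay_j^a\,dc_a$ and $dc_a=dx_{n-a}$. This gives (\ref{eqn:BG}).
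\end{proof}

\section{Crepant Resolution Conjecture for Type D and E Singularities}

In this section $G$ is not cyclic, and $\lambda_1=\lambda_2=\lambda=t/2$. It remains to prove Theorem \ref{thm:Formula}.

\subsection{Quantum cohomology of $[\bP^1/\Gbar]$}

Let $B=[\bP^1/\Gbar]$. Write the eigenvalues of $h\in G$ as $e^{\pm\pi i\theta(h)}$ with $0\leq\theta(h)\leq1$. Put $\phi_1=1$ and $\phi_{-1}=c_1(\mathcal O_{\bP^1}(1))$. For $h\neq\pm1$, let $\phi_h$ be the class of the twisted sector at the fixed point where $h$ rotates by $2\pi\theta(h)$. The $\phi_h$ form a basis of the orbifold cohomology of $B$, indexed by the conjugacy classes of $G$. We measure degrees of curves by $\phi_{-1}$ and record them by $Q$.

\begin{lemma}\label{lm:Class}
The three-point genus zero invariants of $B$ are
$$\langle\phi_{h_1},\phi_{h_2},\phi_{h_3}\rangle=\frac{Q^{(\theta_1+\theta_2+\theta_3-1)/2}}{|\Gbar|}\cdot\#\{(h_1',h_2',h_3'):h_1'h_2'h_3'=-1\},$$
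where $\theta_k=\theta(h_k)$ and $h_k'$ runs over the conjugates of $h_k$.
\end{lemma}

\begin{proof}
Sort the stable maps by their monodromy. The invariant is $|\Gbar|^{-1}$ times a sum over triples $(h_k')$ with product $\pm1$. Each term is a virtual count of sections of a flat $\bP^1$-bundle, and depends only on the triple. We must show that it is $1$ for product $-1$, and $0$ for product $1$.

If the triple has a common fixed point on $\bP^1$, we may replace $\Gbar$ by a cyclic group $\bZ_a$. The small quantum ring of $[\bP^1/\bZ_a]$ is given by $UV=Q^{1/a}$ and $U^a=V^a=\phi_{-1}$, and the lower powers of $U,V$ are the sector classes \cite{MT}. At $Q=1$ this is the group algebra of $\bZ_{2a}$, as required.

Otherwise the component which survives stabilization of the domain is not constant. The dimension constraint is $2\deg=\sum\theta_k-1<2$. An unmarked tree lifts to $\bP^1$ and has degree at least $1$, so there is none. On a nonconstant component, write the developing map locally as $\zeta\mapsto\zeta^{\vartheta}$ with $\vartheta>0$. The Riemann-Hurwitz formula says $2\deg=2+\sum(\vartheta-1)$. The exponent $\vartheta$ is an integer at nonspecial points, and it is at least $\theta_k$ at the $k$-th marking. A chain leading to the $k$-th marking therefore contributes more than $\theta_k$ to $2\deg$. It follows that the domain is smooth, with exponents $\theta_k$ and no other ramification.

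Such a map is a Schwarz map of the hypergeometric equation with exponent differences $\theta_k$. The monodromy of this equation lifts to a triple in $SL_2$ with eigenvalues $e^{\pm\pi i\theta_k}$ and product $-1$. An irreducible triple with product $-1$ is determined up to conjugacy by its traces. So there is exactly one map for product $-1$, and none for product $1$. The map is unobstructed, because $H^1(f^*T_B)$ is a quotient of $H^1(\bP^1,T(-3))=0$.
\end{proof}

Thus the characters of the small quantum ring are $\phi_h\mapsto Q^{\theta(h)/2}\rho[h]$. With $\varepsilon=\rho[-1]$, the idempotent of $\rho$ has squared norm
\begin{equation}\label{eqn:Norm}
\frac{\varepsilon(\dim\rho)^2}{|G||\Gbar|Q^{1/2}}.
\end{equation}
Also $\phi_{-1}*\phi_h=Q^{\theta(h)}\phi_{-h}$.

\subsection{The orbifold point}

We use the mirror theorem for $B$ \cite{Ros,IST} in the form given in \cite{IST}. Put $\mathsf q=Q^{1/|\Gbar|}$ and
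$$F=\sum_ix_i^{a_i}+\sum_i\sum_{0<j<a_i}s_{ij}x_i^j+s_0-\mathsf q^{-1}x_1x_2x_3,$$
graded by $\deg F=\deg z=1$. Then $\mathsf q^{-1}dx_1dx_2dx_3$ is a primitive form. With minus the residue pairing, its Frobenius manifold is the quantum cohomology of $B$. The flat coordinates other than $\log\mathsf q$ are related to $s$ by a homogeneous polynomial change of variables over $\bC[\mathsf q]$.

In particular the $\phi_h$ are represented by homogeneous polynomials whose oscillatory integrals satisfy the quantum differential equation. For $h\neq-1$ they span the same space as $1$ and the $x_i^j$ with $j<a_i$. Modulo exact forms, every monomial in $x$ is a homogeneous $\bC[s,\mathsf q,z]$-combination of the $\phi_h$.

\begin{proposition}
Theorem \ref{thm:Formula} holds for $\cX$ of type $D$ or $E$.
\end{proposition}

\begin{proof}
Let $c^0$ be the value of $s$ at the point $\mathsf q=1$ of the small quantum locus, and let $f$ be the corresponding polynomial $F$. Along this locus put $Q=w^2$ and rescale $x_i$ by $w^{1/a_i}$. Then $F$ becomes $wf$, the primitive form becomes $w\,dx_1dx_2dx_3$, and $\phi_h$ becomes $w^{\theta(h)}\phi_h$.

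Each $\rho$ gives a nondegenerate critical point $x_\rho$ of $f$. Its critical value is $2\varepsilon$, the eigenvalue of $c_1(B)=2\phi_{-1}$. So $p_\rho=(x_\rho,\varepsilon\lambda)$ is a critical point of $W=wf-t\log w$, and $w(p_\rho)$ is as required by (\ref{eqn:Orb}). The variable $\log w$ contributes $2\lambda$ to the Hessian. By (\ref{eqn:Norm}), $\Hess(p_\rho)^{-1}=(\dim\rho/|G|\lambda)^2$.

Let $\theta=\theta(h)$. Let $b_h(w)$ be the formal integral of $w^{\theta}\phi_he^{wf/z}w\,dx$ at $x_\rho$. By Lemma \ref{lm:Class},
$$zw\pd_wb_h=2w^{2\theta}b_{-h},\qquad zw\pd_wb_{-h}=2w^{2-2\theta}b_h.$$
The formal integral of $(wy)^\theta e^{w(y+1/y)/z}dy/y$ at $y=\varepsilon$ satisfies the resulting second order equation for $b_h$. It has the same exponential factor and the same degree, so $b_h$ is a numerical multiple of it.

Now integrate over $w$. The substitution $X_1=w/y$, $X_2=wy$ separates the variables, and the leading term fixes the constant. We get
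$$\cG_{p_\rho}(w^k\phi_h)=\frac{\dim\rho\cdot\rho[(-1)^kh]}{|G|\lambda}\,\gamma_{(k-\theta)/2}(\lambda)\,\gamma_{(k+\theta)/2}(\lambda).$$
The element $h'=(-1)^kh$ has eigenvalues $e^{2\pi i(k\pm\theta)/2}$. If $k>\theta$, the right side is therefore $r_\rho^0(\one_{h'})$ times a polynomial in $\lambda,z$ which does not depend on $\rho$. This polynomial is divisible by $\lambda$ when $h'=1$.

A product of $k\geq1$ of the $X^E$ has the form $w^kx^j$ with $\sum j_i/a_i<k$. Modulo exact forms it is a combination of terms $z^lw^{k-l}\phi_h$ with $l+\theta(h)<k$. This gives (1) and (2) of Lemma \ref{lm:Orb}. Condition (3) holds because $\Theta(w\phi_h)=\one_{-h}$ for $h\neq-1$.
\end{proof}

\subsection{The large radius limit}

Let $v_0,v_{ij}\in\bZ^4$ be the exponents of $w$ and $wx_i^j$, and put $\mathbf e=(1,1,1,1)$. In $\bZ^4/\bZ\mathbf e$, take the cone spanned by the three $v_{ia_i}$, and subdivide it first at $v_0$ and then at the other $v_{ij}$. This gives a semi-projective toric orbifold with a map to $\bP^2$. The surface $Y$ is the preimage of a general line, with equation
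$$\sum_{i=1}^3\prod_{j=1}^{a_i}Z_{ij}^j=0$$
in Cox coordinates \cite{FGL}. It avoids the orbifold locus, and $T$ acts through the cocharacter $v_0$. The divisor $D_0$ cuts out the central curve $E_0$. The $D_{ij}$ with $j<a_i$ cut out the three arms of the Dynkin diagram. If $\mathsf H$ is the class of the line, then
\begin{equation}\label{eqn:Lin}
\sum_jjD_{ij}=\mathsf H\quad(i=1,2,3),\qquad\sum_vD_v=\mathsf H+t.
\end{equation}

\begin{proposition}
Theorem \ref{thm:Formula} holds for $Y$ of type $D$ or $E$.
\end{proposition}

\begin{proof}
The fixed locus consists of isolated points and of $E_0$, whose normal bundle is the $A_1$ resolution. By Propositions \ref{prop:Y} and \ref{prop:YA} and Lemma \ref{lm:Graft}, $Z^Y$ is a graph sum. Its data are power series in the $e^{\sigma\cdot E}$ with $E\neq E_0$, whose coefficients are Laurent series in $e^{\sigma\cdot E_0/4}$.

Define $I(X^a)$ by (\ref{eqn:I}), with two changes. Sum over the $k$ with $a+\sum k_vv=s\mathbf e$ for some $s\geq0$, and include the factor $\prod_{l=1}^s(\mathsf H+lz)$. The line bundle $\mathsf H$ is pulled back from $\bP^2$, so it is convex. The equivariant toric mirror theorem and the quantum Lefschetz theorem \cite{CCIT2,Tse,CCIT3} therefore place $I(1)$ on Givental's cone of $Y$.

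A nonzero term of $I(1)$ has $k_v=D_v\cdot\beta$ with $\beta$ effective. Indeed, $\beta$ is nonnegative on $\mathsf H$ and on all $D_v$ missing some fixed point, and nef line bundles on $Y$ are globally generated. If $\beta\neq0$, then some $k_v$ is negative, since the intersection form is negative definite. By homogeneity $I(1)=1+O(1/z)$. So $I(1)=\sS_{\sigma(c)}(1)$, with a convergent mirror map $\sigma(c)=\sum D_v\log c_v+O(q)$.

As in type $A$ we have $I(\phi)=\sS_\sigma(\Theta(\phi))$. Condition (2) of Lemma \ref{lm:Phase} follows term by term from (\ref{eqn:Lin}). The terms of $I(X^{a+\mathbf e})$ with $s=0$ cause no trouble: they contain a factor $D_{ij}$ from each arm, so they vanish. Condition (1) for $r_i\circ\Theta$ follows from (\ref{eqn:QDE}), once we know that $\mu_v\neq0$ for the basis $v_0,v_{11},v_{21},v_{31}$.

Fix a color. By symmetry we may assume that it belongs to $E_0$ or to the first arm. Let $Y_1\subset Y$ be the complement of the $D_{2j},D_{3j}$ with $j\geq2$. On $Y_1$ the equation eliminates $Z_{31}$, so $Y_1$ is the $A_{a_1}$ resolution.

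Set $q_E=0$ for all $E$ on the second and third arms. The trees of Proposition \ref{prop:Y} which meet our color then lie in $Y_1$. So the data of this color reduce to those of $Y_1$, which are known by Proposition \ref{prop:YA} and Lemma \ref{lm:Data}. On $Y_1$ we have $D_{21}=D_{31}=\mathsf H$, and the surviving terms of $I(1)$ have $k_{21}=k_{31}=s$. Thus $I(1)$ reduces to the series (\ref{eqn:I}) of $Y_1$, with the coefficient $c_{21}c_{31}$ on the last ray. In particular the four values $c_v\mu_v$ have nonzero reductions. Lemma \ref{lm:Phase} now gives $r_i\circ\Theta=C\cG_p$. As before, $C$ and $e^{-\pd_du_i}/w(p)^d$ are independent of $c$.

We compute these constants after reduction. In the coordinates $y_0=c_0w$ and $y_i=c_{i1}wx_i$, the part of $W$ involving $y_2,y_3$ reduces to
$$y_2+y_3-\nu y_2y_3,\qquad\nu=\frac{y_1}{q_{E_0}y_0^2},$$
and $\omega=\pm\sqrt{-1}\,\nu\,dy_2\,dy_3\,d\log y_0\,d\log y_1$. The integral over $y_2,y_3$ is Gaussian and equals $\pm e^{1/\nu z}$. The term $1/\nu=c_{21}c_{31}w/x_1$ is the last monomial of the function (\ref{eqn:WA}) for $Y_1$. So $\cG_p(1)$ and $w(p)$ reduce to the corresponding quantities for $Y_1$, the former up to sign. By Proposition \ref{prop:YA}, $C=\pm1$ and $e^{-\pd_du_i}=w(p)^d$.

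Different colors again give different critical points, so every critical point occurs once. This completes the proofs of Theorems \ref{thm:Formula} and \ref{thm:Main}.
\end{proof}

\end{document}
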